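\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,fullpage,enumerate,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setting}[theorem]{Setting}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{theorem}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cV}{\mathcal V}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\fra}{\mathfrak a}
\newcommand{\frb}{\mathfrak b}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Spec}{Spec}
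\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Nklt}{Nklt}
\DeclareMathOperator{\Nlc}{Nlc}
\DeclareMathOperator{\lct}{lct}

\begin{document}
\title{Test ideals and the connectedness principle in mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove the Koll\'ar--Shokurov connectedness principle for pairs of any dimension over a complete discrete valuation ring of mixed characteristic. The residue characteristic is arbitrary and resolution of singularities is not assumed. The non-klt locus is defined using all real valuations, and is the usual one wherever a log resolution exists. The main step is to show that mixed characteristic test ideals compute the log discrepancy of every real valuation. We deduce this from their effective global generation.
\end{abstract}
\maketitle

\section{Introduction}

Suppose that $\varphi:X\to Z$ is a contraction of complex varieties, that $\Delta\ge0$, and that $-(K_X+\Delta)$ is $\varphi$-nef and $\varphi$-big. Nadel vanishing gives $R^1\varphi_*\mathcal J(X,\Delta)=0$, and so the non-klt locus of $(X,\Delta)$ meets each fiber of $\varphi$ in a connected set. This is the connectedness principle of Shokurov and Koll\'ar \cite{Sho}, \cite[Theorem 17.4]{Kol}. It underlies much of the theory of log canonical centers, thresholds and complements.

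Nadel vanishing fails in positive and mixed characteristic. The principle is known there for excellent surfaces \cite{Tan} and for threefolds of characteristic $p>5$ \cite{NT,FW}, where resolutions and the minimal model program are available. We know of no version in mixed characteristic that is valid in all dimensions.

The usual substitute for the multiplier ideal is the test ideal. Using Bhatt's vanishing theorem \cite{Bha} and the $+$-stable sections of \cite{BMP1,TY}, Hacon, Lamarche and Schwede \cite{HLS} constructed test ideals on quasi-projective schemes of mixed characteristic and proved an effective global generation theorem for them. A perturbed version, which also satisfies the summation and subadditivity formulas, was developed in \cite{BMP2}. These ideals can be nontrivial at klt points, so they do not cut out the non-klt locus. We show that they nevertheless determine it, and that they can replace both the resolution and the vanishing theorem in the connectedness principle.

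Fix a complete discrete valuation ring $V$ of mixed characteristic $(0,p)$. Let $X$ be normal, integral, flat and quasi-projective over $V$, with $K_X+\Delta$ $\bQ$-Cartier. For a nontrivial real valuation $v$ with a center on $X$ set
\[
a_{X,\Delta}(v)=\liminf_{w\to v}a_{X,\Delta}(w).
\]
Here $w$ runs over divisorial valuations with a center on $X$, $a_{X,\Delta}(w)$ is the usual log discrepancy, and the topology is that of pointwise convergence. Let $\Nklt(X,\Delta)$ be the union of the centers of all $v$ with $a_{X,\Delta}(v)\le0$. Let $\Nlc(X,\Delta)$ be the union of the centers of the divisors of negative log discrepancy. We show in Proposition \ref{prop.Nklt} that $\Nklt(X,\Delta)$ is closed, and that it equals $\Nlc(X,\Delta+\epsilon G)$ for $G$ a sufficiently large divisor and $0<\epsilon\ll1$. It is the classical non-klt locus wherever $(X,\Delta)$ has a log resolution. We do not prove that the two agree in general.

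\begin{theoremA}[Theorem \ref{thm.Main}]
Let $\varphi:X\to Z$ be a projective morphism to a quasi-projective $V$-scheme, with $\varphi_*\cO_X=\cO_Z$. Suppose that $\Delta\ge0$, or that $\varphi$ is birational and $\varphi_*\Delta\ge0$. Suppose that $-(K_X+\Delta)$ is $\varphi$-nef, and let $z\in Z$ have residue characteristic $p$.
\begin{enumerate}[\rm(a)]
\item If $-(K_X+\Delta)$ is $\varphi$-big, then $\Nklt(X,\Delta)\cap X_z$ is connected or empty.
\item In any case, at most one connected component of $\Nklt(X,\Delta)\cap X_z$ meets $\Nlc(X,\Delta)$.
\end{enumerate}
\end{theoremA}

In characteristic zero, statements like (b) belong to the generalized connectedness principle of Hacon--Han \cite{HH}, Birkar \cite{Bir} and Filipazzi--Svaldi \cite{FS}, which is proved with the minimal model program.

The following result links test ideals to log discrepancies.

\begin{theoremB}[Corollary \ref{cor.Liminf}]
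If $X=\Spec S$ is affine, then every nontrivial real valuation $v$ with a center on $X$ satisfies
\[
a_{X,\Delta}(v)=\sup\big\{\,t\,v(f)-v\big(\tau(\cO_X,\Delta+t\Div f)\big)\;:\;0\ne f\in S,\ t\in\bQ_{>0}\big\}.
\]
\end{theoremB}

In characteristic zero such formulas rest on resolution of singularities, see \cite{BFJ,JM}. In characteristic $p$, Canton \cite{Can} used Cartier operators to define log discrepancies of real valuations. The difficulty in Theorem B is to find divisors of small log discrepancy near $v$. We first choose a regular Galois alteration on which $v$ has log discrepancy almost zero. On it, subadditivity and global generation show that the values of $v$ in degree $m$ almost bound those in degree $(\dim X+1)m$, in the spirit of \cite{ELS}. A second application of global generation then bounds the log discrepancy of a Rees valuation. The idea for this last estimate comes from the work of Trusiani in characteristic zero, and from Boucksom's appendix to it \cite{Tru}.

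Combining Theorem B with the summation formula lets us add valuations while controlling their log discrepancies (Proposition \ref{prop.Sum}). The filtration involved, and the use of the summation formula to study it, are due to Xu and Zhuang \cite{XZ} in characteristic zero. A first consequence is the inequality of Demailly and Koll\'ar \cite{DK} for arbitrary log canonical pairs.

\begin{theoremC}[Corollary \ref{cor.Lct}]
Suppose $(X,\Delta)$ is log canonical, $\Delta\ge0$, and $\fra,\frb$ are nonzero ideals vanishing at a closed point $x$ of residue characteristic $p$. Then
\[
\lct_x(X,\Delta;\fra+\frb)\le\lct_x(X,\Delta;\fra)+\lct_x(X,\Delta;\frb).
\]
\end{theoremC}

For Theorem A we add, on a cone over $X$, the filtrations defined by two disjoint pieces of the non-klt locus. Zariski's connectedness theorem gives an upper bound for the sum, and disjointness gives a lower bound that contradicts it.

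\section{Preliminaries}

\subsection{Conventions}
Let $K$ be the fraction field of $V$. A \emph{variety} is a normal integral scheme, flat and quasi-projective over $V$. It is a \emph{model} of its function field $F$. With $n=\operatorname{trdeg}F/K$, we view $\omega_X=\omega_{X/V}$ inside $\Omega^n_{F/K}$. Alterations are normal and projective. In a \emph{pair} $(X,\Delta)$, the $\bQ$-divisor $\Delta$ need not be effective, and $K_X+\Delta$ is $\bQ$-Cartier. A divisor $t\Div f$ with $t\in\bQ$ is called \emph{$\bQ$-principal}.

A \emph{valuation} is a nontrivial real valuation of $F$ that is nonnegative on $V$. We use the word center both for a point and for its closure. A valuation is \emph{divisorial} if it is a positive multiple of $\ord_E$ for a prime divisor $E$ on some model. By Abhyankar's inequality, a divisorial valuation restricts to a divisorial or trivial one on any subfield containing $K$. If $D$ is $\bQ$-Cartier on $X$, then $v\mapsto v(D)$ is continuous, because a multiple of $D$ is a difference of globally generated divisors.

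\subsection{Test modules}
For $\Gamma$ $\bQ$-Cartier, $\fra$ a nonzero ideal and $t\in\bQ_{\ge0}$, let $\tau(\omega_X,\Gamma,\fra^t)\subseteq\Omega^n_{F/K}$ be the coherent test module of \cite{BMP2}. When $\fra=\cO_X$ it is a small perturbation of the $+$-test module of \cite{HLS}. If $K_X=\Div\omega$, then $\tau(\cO_X,\Delta)\subseteq F$ is defined by $\tau(\cO_X,\Delta)\cdot\omega=\tau(\omega_X,K_X+\Delta)$.

The following properties are in \cite[Theorem B and the discussion preceding it]{BMP2}. For (g) and (h) see also \cite[Section 4.5 and Theorem 6.1]{HLS}, and for the description of $\mathbf B^0$ by alterations used in (h) see \cite[Corollary 4.13]{BMP1}.

\begin{theorem}\label{thm.Tau}
Let $X$ be a variety.
\begin{enumerate}[\rm(a)]
\item For every sufficiently large Cartier divisor $G\geq0$, every $0<\epsilon\ll1$, and every sufficiently large alteration $\pi:Y\to X$ with $\fra\cO_Y=\cO_Y(-M)$,
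\[
\tau(\omega_X,\Gamma,\fra^t)=\Tr\,\pi_*\cO_Y\big(K_Y-\pi^*(\Gamma+\epsilon G)-tM\big).
\]
\item Test modules commute with \'etale pullback, and are multiplier modules on $X_K$.
\item If $D\ge0$ is Cartier, then $\tau(\omega_X,\Gamma+\epsilon D)=\tau(\omega_X,\Gamma)$ for $0<\epsilon\ll1$.
\item If $\pi:Y\to X$ is finite surjective, then $\Tr\,\pi_*\tau(\omega_Y,\pi^*\Gamma,(\fra\cO_Y)^t)=\tau(\omega_X,\Gamma,\fra^t)$.
\item $\tau(\omega_X,\Gamma,(f_1,\dots,f_r)^t)=\sum_{t_1+\dots+t_r=t}\tau(\omega_X,\Gamma+\sum t_i\Div f_i)$, where $t_i\in\bQ_{\ge0}$.
\item If $X$ is regular, then $\tau(\cO_X,r\Gamma)\subseteq\tau(\cO_X,\Gamma)^r$ for all integers $r\geq1$.
\item $\tau(\omega_X,\Gamma)=\omega_X(-\lfloor\Gamma\rfloor)$ where $X$ is regular and $\Gamma$ has simple normal crossings.
\item Suppose $X$ is projective over $V$, $H$ is ample and globally generated, and $H-\Gamma$ is ample. Then $\tau(\omega_X,\Gamma)\otimes\cO_X((n+1)H)$ is generated by global sections that, for every alteration $\pi:Y\to X$, are traces of global sections of $\cO_Y(K_Y-\lfloor\pi^*\Gamma\rfloor+(n+1)\pi^*H)$.
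\end{enumerate}
\end{theorem}

By (a), the test module is monotone in $\Gamma$ and $\fra$, and depends only on the integral closure of $\fra$. Adding a Cartier divisor $D$ to $\Gamma$ twists it by $-D$. Also $\tau(\omega_X,\Gamma)\subseteq\Tr\,\pi_*\cO_Y(K_Y-\lfloor\pi^*\Gamma\rfloor)$ for every alteration $\pi$, including the identity. We allow $\fra$ to be a fractional ideal, by moving a denominator into $\Gamma$.

\subsection{Alterations and Izumi's theorem}
We use de Jong's theorem in the following form \cite[Theorem 5.13 and Corollary 5.15]{dJ}. Given a variety $X$, a proper closed subset, and a finite extension of $F$, there is an alteration $Y\to X$ with these properties. The scheme $Y$ is regular, its function field is Galois over $F$ and contains the given extension, and the Galois group acts on $Y$. The preimage of the closed subset lies in an invariant simple normal crossings divisor. We call $Y$ a \emph{regular Galois alteration}.

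\begin{lemma}\label{lem.Izumi}
Let $x\in X$ be a closed point of residue characteristic $p$, and let $v,w$ be divisorial valuations. Suppose that the center of $v$ contains $x$ and that the center of $w$ is $x$. Then $v\le cw$ on $\cO_{X,x}$ for some $c>0$.
\end{lemma}
\begin{proof}
If the center of $v$ is $x$, this is the Izumi--Rees theorem \cite{Rees,HS}, since $\cO_{X,x}$ is excellent and normal. In general, $v$ is the restriction of a multiple of $\ord_E$ for a divisor $E$ on a regular alteration $Y$. Choose a closed point $y\in E$ over $x$. Then $\ord_E\le\ord_y$ on $\cO_{Y,y}$, and the first case applies to $\ord_y|_F$.
\end{proof}

\section{Log discrepancies via test modules}

\begin{definition}\label{def.Wt}
Let $v$ be a valuation with center $x\in X$, and let $0\ne\omega\in\Omega^n_{F/K}$. The \emph{weight} of $\omega$ at $v$ is
\[
\wt_v(\omega)=\sup\{\,v(\omega/\theta)+v(\Gamma)\,\}\in(-\infty,\infty],
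\]
where $\Gamma$ is $\bQ$-principal and $0\ne\theta\in\tau(\omega_X,\Gamma)_x$. We set $\wt_v(0)=\infty$.
\end{definition}

Clearly $\wt_v(f\omega)=v(f)+\wt_v(\omega)$. By Theorem \ref{thm.Tau}(e),
\begin{equation}\label{eq.Basic}
\theta\in\tau(\omega_X,\Gamma,\fra^t)_x\quad\Longrightarrow\quad\wt_v(\theta)\ge v(\Gamma)+t\,v(\fra).
\end{equation}

\begin{proposition}\label{prop.Model}
The weight does not depend on the model $X$. Moreover, for a prime divisor $E$ on any model, $\wt_{\ord_E}(\omega)=1+\ord_E(\omega)$.
\end{proposition}
\begin{proof}
The definition is local, so it suffices to prove $\wt_v^Y\le\wt_v^X$ for two projective models $X,Y$. Choose a finite set $\Lambda\subset F$ containing $1$, with $v\ge0$ on $\Lambda$, such that $\Lambda\cO_Y=\cO_Y(H)$ with $H$ ample. Then $H=0$ near the center $y\in Y$ of $v$.

Fix a $\bQ$-principal $\Gamma$. Choose $G_X$ as in Theorem \ref{thm.Tau}(a) for $(X,\Gamma,(\Lambda\cO_X)^{n+1})$. Choose a Cartier divisor $G\ge0$ on $Y$ that dominates $G_X$ after pulling back to a common model. Apply Theorem \ref{thm.Tau}(h) to $\Gamma+\epsilon G$ for small $\epsilon$. By (c), the resulting sections $\theta$ generate $\tau(\omega_Y,\Gamma)_y$. They are traces from alterations dominating $X$, so by (a) they lie in $\tau(\omega_X,\Gamma,(\Lambda\cO_X)^{n+1})$. Thus $\wt^X_v(\theta)\ge v(\Gamma)$ by \eqref{eq.Basic}. The same then holds for every $\theta\in\tau(\omega_Y,\Gamma)_y$, which proves $\wt^Y_v\le\wt^X_v$.

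For the last statement, use Theorem \ref{thm.Tau}(g) at the generic point of $E$.
\end{proof}

\begin{definition}\label{def.A}
For a pair $(X,\Delta)$ and a valuation $v$ with a center on $X$, set
\[
a_{X,\Delta}(v)=\wt_v(\omega)-v(\Div\omega+\Delta).
\]
\end{definition}

We work with this definition from now on. Corollary \ref{cor.Liminf} will identify it with the one in the introduction. By Proposition \ref{prop.Model} it is unchanged by crepant pullback, and it is the usual log discrepancy if $v$ is divisorial. If $X=\Spec S$, twisting by principal divisors gives
\begin{equation}\label{eq.Sup}
a_{X,\Delta}(v)=\sup\big\{\,t\,v(f)-v\big(\tau(\cO_X,\Delta+t\Div f)\big):0\ne f\in S,\ t\in\bQ_{>0}\big\},
\end{equation}
and the supremum is the same if we allow all $f\in F^\times$. Together with Theorem \ref{thm.Tau}(c), this shows that
\begin{equation}\label{eq.Positive}
a_{X,\Delta}(v)>0\quad\text{if }1\in\tau(\cO_X,\Delta)\text{ at the center of }v.
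\end{equation}

\begin{lemma}\label{lem.Trace}
Let $F'/F$ be a finite extension and $\eta\in\Omega^n_{F'/K}$. Then $\wt_v(\Tr\eta)\ge\min_i\wt_{v_i}(\eta)$, where the $v_i$ are the extensions of $v$ to $F'$.
\end{lemma}
\begin{proof}
Let $X$ be an affine model on which $v$ has a center, and let $X'$ be its normalization in $F'$. We may assume $\eta\ne0$. Fix a $\bQ$-principal $\Gamma$ on $X$ with $v(\Gamma)<\min_i\wt_{v_i}(\eta)$. Since $v$ is nontrivial, it suffices to prove $\wt_v(\Tr\eta)\ge v(\Gamma)$.

For each $i$ there are a $\bQ$-principal $\Gamma_i$ and a global section $\theta_i$ of $\tau(\omega_{X'},\Gamma_i)$ with $v_i(\eta/\theta_i)+v_i(\Gamma_i)>v(\Gamma)$. Write $\Gamma_i+\Div(\eta/\theta_i)=\Gamma+\frac1m\Div h_i$ with $m\geq1$. Then $v_i(h_i)>0$ and $\eta\in\tau(\omega_{X'},\Gamma+\frac1m\Div h_i)$.

By weak approximation we can write $1=\sum e_i$ with $v_j(e_i^mh_i)\ge0$ for all $i,j$. Let $\mathfrak g$ be the fractional ideal on $X$ generated by $1$ and the coefficients of the characteristic polynomials of the $e_i^mh_i$. Then $v(\mathfrak g)=0$, and each $e_i^mh_i$ is integral over $\mathfrak g\cO_{X'}$. So each $e_i\eta$, and hence $\eta$, lies in $\tau(\omega_{X'},\Gamma,(\mathfrak g\cO_{X'})^{1/m})$. Now apply Theorem \ref{thm.Tau}(d) and \eqref{eq.Basic}.
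\end{proof}

The next statement is our replacement for local uniformization.

\begin{proposition}\label{prop.Almost}
Suppose $\wt_v$ is finite on nonzero forms, and let $\epsilon>0$. There is a regular Galois alteration $Y$ of a projective model of $F$ such that $a_{Y,0}(v')\le\epsilon$ for every extension $v'$ of $v$.
\end{proposition}
\begin{proof}
Let $x$ be the center of $v$ on a projective model $X$. Choose $\theta\in\tau(\omega_X,t\Div f)_x$ with $\wt_v(\theta)\le t\,v(f)+\epsilon$. Let $\pi:Y\to X$ be a regular Galois alteration whose function field contains a root $f^t$. Then $\theta=\Tr(f^t\theta')$ with $\theta'\in(\pi_*\omega_Y)_x$. By Lemma \ref{lem.Trace}, $\wt_{v'}(\theta')\le\epsilon$ for some extension $v'$. Since $\theta'$ is regular at the center of $v'$, we get $a_{Y,0}(v')\le\epsilon$. The Galois group acts on $Y$ and permutes the extensions transitively.
\end{proof}

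\section{Approximation by divisorial valuations}

\begin{theorem}\label{thm.Approx}
Let $v$ be a valuation with a center on $X$, and suppose $\wt_v(\omega)<\infty$. For every finite set $\Sigma\subset F^\times$ and every $\epsilon>0$ there is a divisorial valuation $w$, whose center on $X$ contains that of $v$, such that
\[
|w(g)-v(g)|\le\epsilon\ \text{ for }g\in\Sigma,\qquad \wt_w(\omega)\le\wt_v(\omega)+\epsilon.
\]
\end{theorem}
\begin{proof}
We may assume that $X=\Spec S$ and that $v(g)\ne0$ for some $g\in\Sigma$.

Suppose first that $v(p)=0$. Take a resolution of $X_K$ on which the divisors of $\omega$ and of the elements of $\Sigma$ are supported on a simple normal crossings divisor. Let $E_1,\dots,E_s$ be its components through the center of $v$, so that $s\geq1$. Theorem \ref{thm.Tau}(g), applied to $(1-\delta)\sum E_i$ with $\delta\to0$, gives
\[
\wt_v(\omega)\ge\sum v(E_i)(1+\ord_{E_i}\omega).
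\]
Take for $w$ a monomial valuation in the $E_i$, on the stratum through the center of $v$, with rational weights close to the $v(E_i)$.

From now on normalize so that $v(p)=1$. It suffices to prove the inequalities with $\epsilon$ multiplied by a constant depending only on $n$.

\smallskip\noindent\emph{Step 1: choices.}
Take $Y$ as in Proposition \ref{prop.Almost}, with function field $F'$. Put $\chi=\min_{v'}v'$, the minimum being over the extensions of $v$ to $F'$.

Choose a divisor $A\ge0$ on $Y$ that contains none of the centers of the $v'$, with $A\sim K_Y+(n+1)A_0$ and $A_0$ very ample. By Theorem \ref{thm.Tau}(h), $\tau(\cO_Y,\Gamma)\otimes\cO_Y(A)$ is globally generated for every $\bQ$-principal $\Gamma$.

A finite-dimensional normed space over a complete valued field has almost orthogonal bases \cite[Section 2.6]{BGR}. Apply this to $F'\otimes_F\widehat F=\prod_{v'}\widehat{F'}_{v'}$, in which $F'$ is dense. We get an $F$-basis $(b_i)$ of $F'$ such that
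\begin{equation}\label{eq.Orth}
h=\sum h_ib_i,\ h_i\in F\quad\Longrightarrow\quad v(h_i)+\chi(b_i)\ge\chi(h)-\epsilon\ \text{ for all }i.
\end{equation}
Let $(b_i^*)$ be the dual basis for the trace form. Also choose a finite set $\Pi\subset F^\times$ such that each $g\in F^\times$ satisfies $0\le v(g\varpi p^k)\le\epsilon$ for some $\varpi\in\Pi$ and $k\in\bZ$.

For a Galois invariant divisor $D\geq0$ on $Y_K$, consider the finite-dimensional $K$-vector spaces
\[
W'_m=H^0(Y_K,\cO(mD))\subset F',\qquad W_m=W'_m\cap F.
\]
Fix $D$ so large that $D\ge A_K$ and $D\ge\Div_{Y_K}\omega$. We also require $W'_1$ to contain the $b_i$, the $b_i^*$, the elements of $\Sigma\cup\Pi$ and their inverses, and a set of $V$-algebra generators of $S$. Let $m\gg0$.

\smallskip\noindent\emph{Step 2: the valuation $w$.}
Since $K$ is complete, $\Lambda=\{g\in W_{m+3}:v(g)\ge0\}$ is a finite $V$-module. It contains $1$ and the generators of $S$, so it defines a birational map from $X$ into a projective space over $V$. Let $T$ be the normalization of the closure of the image. Then $\Lambda\cO_T=\cO_T(H)$ with $H\geq0$ ample and globally generated.

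The center of $v$ on $T$ lies in the special fiber and in the open set $T\setminus\Supp H$, which maps to $X$. Let $E$ be a component of the special fiber containing this center, and put $w=\ord_E/\ord_E(p)$. Then $w\ge0$ on $\Lambda$, and the center of $w$ on $X$ contains that of $v$.

For $\varpi\in\Pi$ fix integers $k$ and $l>0$ with $v(\varpi)\le k/l\le v(\varpi)+\epsilon$. As $m\gg0$ we have $p^k\varpi^{-l}\in\Lambda$, and so $w(\varpi)\le v(\varpi)+\epsilon$. For $0\ne g\in W_{m+2}$, choose $\varpi$ and $k$ with $0\le v(g\varpi p^k)\le\epsilon$. Then $g\varpi p^k\in\Lambda$, and it follows that
\begin{equation}\label{eq.Low}
w(g)\ge v(g)-2\epsilon\qquad\text{for }g\in W_{m+2}.
\end{equation}
In particular $|w-v|\le2\epsilon$ on $\Sigma$.

\smallskip\noindent\emph{Step 3: higher degrees.}
Put $r=n+2$. We claim that
\begin{equation}\label{eq.High}
w(g)\ge v(g)-6r\epsilon\qquad\text{for }0\ne g\in W_{rm}.
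\end{equation}
Let $w'$ be an extension of $w$ to $F'$. The coefficients of the characteristic polynomial of $b_i$ lie in $W_m$. By \eqref{eq.Low} and the Newton polygon, $w'(b_i)\ge\chi(b_i)-2\epsilon$.

Put $\Gamma=\frac1r\Div_Yg$, and let $h\in F'$ be a global section of $\tau(\cO_Y,\Gamma)\otimes\cO_Y(A)$. Since $\tau(\cO_Y,\Gamma)\subseteq\cO_Y(-\lfloor\Gamma\rfloor)$, we have $h\in W'_{m+1}$. So its coordinates $h_i=\Tr(hb_i^*)$ lie in $W_{m+2}$. Since $a_{Y,0}(v')\le\epsilon$ and $v'(A)=0$ for all $v'$, we have $\chi(h)\ge v(g)/r-\epsilon$. Now \eqref{eq.Orth} and \eqref{eq.Low} give
\[
w'(h)\ge\min_i\big(v(h_i)+\chi(b_i)\big)-4\epsilon\ge v(g)/r-6\epsilon.
\]
These sections generate $\tau(\cO_Y,\Gamma)\otimes\cO_Y(A)$, which contains $\tau(\cO_Y,\Gamma)$. By subadditivity, $g\cO_Y=\tau(\cO_Y,r\Gamma)\subseteq\tau(\cO_Y,\Gamma)^r$. This proves \eqref{eq.High}.

\smallskip\noindent\emph{Step 4: the weight.}
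Put $\iota=1/\ord_E(p)$, and choose a rational $t\geq0$ with $\iota-\epsilon\le t<\iota$. Then $\tau(\omega_T,t\Div p)=\omega_T$ at the generic point of $E$. So among the sections of $\tau(\omega_T,t\Div p)\otimes\cO_T((n+1)H)$ given by Theorem \ref{thm.Tau}(h) there is a form $\theta$ with $\ord_E(\theta)=0$. Thus $\wt_w(\theta)=\iota$. As $H=0$ near the center of $v$, \eqref{eq.Basic} and Proposition \ref{prop.Model} give $\wt_v(\theta)\ge t$.

The form $\theta$ is a trace from a model of $F'$ dominating both $Y$ and $T$. Hence it is the sum of the Galois conjugates of a form whose poles on $Y_K$ are bounded by $(n+1)(m+3)D$. Therefore
\[
g=\theta/\omega\in W_{(n+1)(m+3)+1}\subseteq W_{rm}.
\]
By \eqref{eq.High},
\[
\wt_w(\omega)=\iota-w(g)\le\wt_v(\theta)+\epsilon-v(g)+6r\epsilon=\wt_v(\omega)+(6r+1)\epsilon.\qedhere
\]
\end{proof}

Recall that $w\mapsto w(D)$ is continuous for $\bQ$-Cartier $D$. So in Theorem \ref{thm.Approx} we may also require $a_{X,\Delta}(w)\le a_{X,\Delta}(v)+\epsilon$ for finitely many pairs $(X,\Delta)$ at once.

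\begin{corollary}\label{cor.Liminf}
We have $a_{X,\Delta}(v)=\liminf_{w\to v}a_{X,\Delta}(w)$, where $w$ runs over divisorial valuations with a center on $X$. In particular, \eqref{eq.Sup} gives Theorem B.
\end{corollary}
\begin{proof}
Computed on a projective model, $v\mapsto\wt_v(\omega)$ is a supremum of continuous functions. So $a_{X,\Delta}$ is lower semicontinuous, which gives $\le$. Theorem \ref{thm.Approx} gives $\ge$.
\end{proof}

\section{The non-klt locus}

Call a $\bQ$-Cartier divisor $G\ge0$ a \emph{test divisor} for $(X,\Delta)$ if $\tau(\cO_X,\Delta)=\cO_X$ outside $\Supp G$. By Theorem \ref{thm.Tau}(g), any $G$ whose support contains $\Supp\Delta$ and the singular locus is a test divisor. A \emph{semivaluation} on a ring is a function satisfying the axioms of a valuation, except that it may be trivial and may take the value $\infty$ on nonzero elements.

\begin{lemma}\label{lem.Kernel}
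Let $X=\Spec S$ and let $\Div g$ be a test divisor. Let $u$ be a semivaluation on $S$ with $u(g)<\infty$, extended to $S[1/g]$. Suppose that there is a real number $c$ with
\[
u(h)\ge t\,u(f)+c\quad\text{for all }0\ne f\in S,\ t\in\bQ_{>0},\ h\in\tau(\cO_X,\Delta+t\Div f).
\]
Then $u(f)<\infty$ for all $f\ne0$.
\end{lemma}
\begin{proof}
For small $t$, Theorem \ref{thm.Tau}(c) allows us to take for $h$ a power of $g$.
\end{proof}

\begin{proposition}\label{prop.Nklt}
Let $(X,\Delta)$ be a pair with a test divisor $G$, and let $N=\Nklt(X,\Delta)$.
\begin{enumerate}[\rm(a)]
\item $N$ is closed, and $N=\Nlc(X,\Delta+\epsilon G)$ for $0<\epsilon\ll1$.
\item There is $\gamma>0$ such that $v(\mathcal I_N)\ge\gamma$ for every valuation $v$ with $a_{X,\Delta}(v)=-1$.
\end{enumerate}
\end{proposition}
\begin{proof}
We may assume $X=\Spec S$ and $G=\Div g$. Write $a=a_{X,\Delta}$ and $N(\epsilon)=\Nlc(X,\Delta+\epsilon G)$. For $\epsilon\ge0$, let $\cK(\epsilon)$ be the set of valuations $u$ with a center on $X$ such that $u(g)=1$ and $a(u)\le\epsilon$. By \eqref{eq.Sup} and Lemma \ref{lem.Kernel}, $\cK(\epsilon)$ is closed in $[0,\infty]^S$, hence compact. By \eqref{eq.Positive}, every $v$ with $a(v)\le\epsilon v(g)$ has a multiple in $\cK(\epsilon)$.

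Let $N'(\epsilon)$ be the union of the centers of the elements of $\cK(\epsilon)$. Thus $N'(0)=N$, and for $\epsilon>0$ Theorem \ref{thm.Approx} gives
\[
N(\epsilon)\subseteq N'(\epsilon)\subseteq N(2\epsilon).
\]
Suppose $x\notin N'(\epsilon)$. For each $u\in\cK(\epsilon)$ there is $h\in S$ with $h(x)\ne0$ and $u(h)>0$. By compactness, a finite product of these works for all $u$. Hence $N'(\epsilon)$ is closed. By Noetherianity it is independent of $\epsilon$ for $0<\epsilon\ll1$.

If $x$ lies in this stable set, then the $u\in\cK(\epsilon)$ whose center contains $x$ form nested nonempty compact sets. Their intersection is nonempty, so $x\in N$. This proves (a).

For (b), choose $e\geq1$ with $g^e\in\tau(\cO_X,\Delta)$. If $a(v)=-1$, then $e\,v(g)\ge1$ and $v/v(g)\in\cK(0)$. The positive continuous function $u\mapsto u(\mathcal I_N)$ on $\cK(0)$ has a positive lower bound.
\end{proof}

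By (a) and Theorem \ref{thm.Tau}(b), the non-klt locus commutes with \'etale pullback. Suppose that $(X,\Delta)$ has a log resolution. By \eqref{eq.Positive} and Theorem \ref{thm.Tau}(g), any $v$ with $a_{X,\Delta}(v)\le0$ is centered there in a divisor of log discrepancy at most $0$. So in this case $N$ is the classical non-klt locus.

\section{Adding valuations}

\begin{setting}
Let $X=\Spec S$, and let $(X,\Theta_1),\dots,(X,\Theta_q)$ be pairs. Put
\[
\tau(f^t)=\sum_j\tau(\cO_X,\Theta_j+t\Div f).
\]
Let $S\subseteq B\subseteq F$ be a ring such that $\tau(f^t)\subseteq B$ for all $0\ne f\in B$ and $t\in\bQ_{>0}$.
\end{setting}

A \emph{seminorm} is a function $\chi:B\to[0,\infty]$ with $\chi(0)=\infty$, $\chi(1)=0$, $\chi(f-g)\ge\min\{\chi(f),\chi(g)\}$ and $\chi(fg)\ge\chi(f)+\chi(g)$. It is \emph{radical} if $\chi(f^k)=k\chi(f)$ for all $f$ and all $k\ge1$. For a real number $c$, we say that $\chi$ satisfies $(P_c)$ if
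\[
\chi(h)\ge t\chi(f)+c\quad\text{for all }0\ne f\in B,\ t\in\bQ_{>0},\ h\in\tau(f^t).
\]
By \eqref{eq.Sup}, a valuation $v$ that is nonnegative on $B$ satisfies $(P_c)$ if and only if $a_{X,\Theta_j}(v)\le-c$ for all $j$. An infimum of seminorms satisfying $(P_c)$ satisfies $(P_c)$.

\begin{proposition}\label{prop.Sum}
For $i=1,2$ let $\chi_i$ be a seminorm satisfying $(P_{c_i})$, with $\chi_1$ positive on some nonzero element. Let $w_*$ be a valuation with $w_*\ge\chi_1+\chi_2$ on $B$. Then for all $0\ne f_0\in B$ and $\epsilon>0$ there is a valuation $u$ with
\[
u\ge\chi_1+\chi_2\text{ on }B,\qquad u(f_0)\le w_*(f_0)+\epsilon,\qquad a_{X,\Theta_j}(u)\le-c_1-c_2\text{ for all }j.
\]
\end{proposition}
\begin{proof}
Put $c=c_1+c_2$. Define seminorms
\[
\chi(f)=\sup_{f=f_1+\dots+f_r}\ \min_l\big(\chi_1(f_l)+\chi_2(f_l)\big),\qquad\widehat\chi(f)=\lim_k\frac{\chi(f^k)}k,
\]
where the $f_l$ lie in $B$. Then $\widehat\chi$ is radical, and $\chi_1+\chi_2\le\chi\le\widehat\chi\le w_*$.

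We claim that $\widehat\chi$ satisfies $(P_c)$. Suppose $f^k=\sum f_l$ with $f_l\ne0$ and $\chi_1(f_l)+\chi_2(f_l)\ge\lambda$. By Theorem \ref{thm.Tau}(e), every element of $\tau(f^t)$ is a sum of elements $h\in\tau(\prod f_l^{t_l})$ with $\sum t_l=t/k$. Each such $h$ has $\chi_i(h)\ge\sum t_l\chi_i(f_l)+c_i$. Hence $\chi_1(h)+\chi_2(h)\ge t\lambda/k+c$, and the claim follows.

We now extract a valuation by a standard localization argument, cf.\ \cite[Section 1.3]{BGR} and \cite[Chapter 1]{Ber}. If $\psi$ is a radical seminorm and $\psi(b)<\infty$, then the increasing limit
\[
\psi^b(f)=\lim_k\big(\psi(b^kf)-k\psi(b)\big)
\]
is a radical seminorm. It satisfies $\psi^b\ge\psi$ and $\psi^b(bf)=\psi(b)+\psi^b(f)$. It inherits $(P_c)$ from $\psi$, because $\tau((b^kf)^t)=b^{kt}\tau(f^t)$ when $kt\in\bZ$.

Let $\Div g$, with $g\in S$, be a test divisor for all the $\Theta_j$. Put $b_0=f_0^eg$ with $e\gg0$. Consider the radical seminorms $\psi\ge\widehat\chi$ that satisfy $(P_c)$ and have $\psi(b_0f)=\widehat\chi(b_0)+\psi(f)$ for all $f$. This set contains $\widehat\chi^{b_0}$, and is stable under suprema of chains and under $\psi\mapsto\psi^b$. By Zorn's lemma it has a maximal element $u$. Then $u^b=u$ whenever $u(b)<\infty$, so $u$ is a semivaluation.

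We have $e\,u(f_0)+u(g)=\widehat\chi(b_0)\le e\,w_*(f_0)+w_*(g)$. This gives the bound on $u(f_0)$. It also gives $u(g)<\infty$, so $u$ is a valuation by Lemma \ref{lem.Kernel}.
\end{proof}

\begin{corollary}\label{cor.Lct}
Theorem C holds.
\end{corollary}
\begin{proof}
Let $v_1,v_2$ be divisorial valuations with centers through $x$ and with $v_1(\fra)=v_2(\frb)=1$. Apply Proposition \ref{prop.Sum} with $B=\cO_{X,x}$ and $\chi_i=v_i$, where $w_*$ is given by Lemma \ref{lem.Izumi}. We obtain $u$ with center through $x$, with $u(\fra+\frb)\ge1$, and with $a_{X,\Delta}(u)\le a_{X,\Delta}(v_1)+a_{X,\Delta}(v_2)$. By Theorem \ref{thm.Approx}, this last sum is an upper bound for $\lct_x(X,\Delta;\fra+\frb)$. Take the infimum over $v_1$ and $v_2$.
\end{proof}

\section{The connectedness principle}

\begin{theorem}\label{thm.Main}
Let $(X,\Delta)$ be a pair, and let $\varphi:X\to Z$ be a projective morphism of varieties with $\varphi_*\cO_X=\cO_Z$. Suppose that $\Delta\ge0$, or that $\varphi$ is birational and $\varphi_*\Delta\ge0$. Suppose that $M=-(K_X+\Delta)$ is $\varphi$-nef. Let $z\in Z$ have residue characteristic $p$, and put $N=\Nklt(X,\Delta)$.
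\begin{enumerate}[\rm(a)]
\item If $M$ is $\varphi$-big, then $N\cap X_z$ is connected or empty.
\item In any case, at most one connected component of $N\cap X_z$ meets $\Nlc(X,\Delta)$.
\end{enumerate}
\end{theorem}
\begin{proof}
We may assume $Z$ is affine. In case (a), write $M\sim_{\bQ}A+G$ with $A$ ample and $G\ge0$. Ampleness is an open condition, so we may enlarge $G$ to a test divisor. For $0<\epsilon\ll1$ the divisor $-(K_X+\Delta+\epsilon G)$ is ample. By Proposition \ref{prop.Nklt}, $N$ is both the non-klt and the non-lc locus of $(X,\Delta+\epsilon G)$. So (a) follows from (b).

Suppose (b) fails. The finite part of the Stein factorization of $N\to Z$ splits \'etale locally at $z$. So after replacing $Z$ by an affine \'etale neighborhood of $z$, we have $N=N_1\sqcup N_2$ with the $N_i$ closed, and each $N_i$ contains a non-lc center that meets $X_z$. Specializing $z$, we may assume it is a closed point.

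Write $a=a_{X,\Delta}$. Let $\cV_i$ be the set of divisorial valuations $v$ with $a(v)=-1$ and center in $N_i$. Fix $v_i\in\cV_i$ whose center meets $X_z$.

\smallskip\noindent\emph{Step 1: the cone.}
Fix a very ample $L$. Let $S=\bigoplus_{m\ge0}H^0(X,\cO_X(mL))$ and $C=\Spec S$. For a rational section $f$ of $\cO_X(mL)$, let $v(f)$ denote the value of a local equation of $f$. For $\kappa\ge0$, extend $v$ to a valuation of the function field of $C$ by
\[
v^\kappa\Big(\sum f_m\Big)=\min_m\big(v(f_m)+\kappa m\big).
\]
Let $B_m$ consist of the rational sections $f$ of $\cO_X(mL)$ that have poles only along the negative components of $\Delta$ and satisfy $v(f)\ge0$ for all $v\in\cV_1\cup\cV_2$. Put $B=\bigoplus_{m\ge0}B_m\supseteq S$.

There is $0\ne b\in S_0$ with $b^mB_m\subseteq S_m$ for all $m$. If $\Delta\ge0$, take $b=1$. In the birational case, take $b=b_1b_2$, where $b_1,b_2\in S_0$ satisfy $\Div_Zb_1\ge\varphi_*L$ and $\Div_Xb_2\ge-L$.

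\smallskip\noindent\emph{Step 2: a path from $v_1$ to $v_2$.}
Take a projective birational model of $X$ on which $v_1$ and $v_2$ are given by divisors and the fiber over $z$ is a Cartier divisor. Let $Y$ be a regular Galois alteration of it, with group $\mathcal G$. We may assume that the preimages of these divisors and of $\Supp\Delta$ lie in an invariant simple normal crossings divisor.

By Zariski's connectedness theorem, the fiber of $Y/\mathcal G$ over $z$ is connected. So $\mathcal G$ permutes the connected components of $Y_z$ transitively. Hence there are prime divisors $E_0,\dots,E_{l+1}$ on $Y$, with $l\ge1$, such that $E_0$ lies over $v_1$, $E_{l+1}$ lies over $v_2$, the others are contained in $Y_z$, and consecutive ones meet. We allow consecutive ones to be equal.

Put $w_j=c_j\ord_{E_j}|_F$, where $c_0$ and $c_{l+1}$ are chosen so that $w_0=v_1$ and $w_{l+1}=v_2$. We can choose $c_1,\dots,c_l>0$ and a rational $\kappa>0$ so that
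\begin{equation}\label{eq.Dominate}
w_j^\kappa(f)\ge2v_i(f)+\tfrac12\kappa m\qquad\text{for }f\in B_m,\ 1\le j\le l,\ i=1,2.
\end{equation}
Indeed, let $\nu=\ord_{E_j}|_F$. The valuation $\nu^1$ is divisorial and is centered at the vertex of $C$ over $z$. This point lies in the center of $v_i^0$. By Lemma \ref{lem.Izumi} there is $c>0$ with
\[
v_i(f)\le v_i(b^mf)\le c\big(\nu(f)+m\nu(b)+m\big).
\]
So it suffices to take $c_j=2c$ and $\kappa\ge4c(\nu(b)+1)$.

For $0\le s\le1$, let $w_{j+s}$ be the restriction to $F$ of the monomial valuation with weights $(1-s)c_j$ and $sc_{j+1}$ at a fixed generic point of $E_j\cap E_{j+1}$. If $E_j=E_{j+1}$, interpolate linearly. For $0\ne f\in B_m$, the poles of $f$ on $Y$ lie in the simple normal crossings divisor. So on each interval $[j,j+1]$, the function $t\mapsto w_t(f)$ is a minimum of finitely many affine functions.

Define seminorms on $B$ by
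\[
\chi_i=\inf_{v\in\cV_i}v^\kappa.
\]
By \eqref{eq.Dominate} and concavity, $w_t^\kappa\ge\frac12\min\{\chi_1,\chi_2\}$ for all $t\in[0,l+1]$.

\smallskip\noindent\emph{Step 3: a balanced point on the path.}
For $x\in[-1,1]$ put
\[
\rho_t(x)=\inf\big\{\,w_t^\kappa(f)/k\;:\;\chi_1(f)\ge(1+x)k,\ \chi_2(f)\ge(1-x)k\,\big\},
\]
where $f\in B$ is nonzero and homogeneous and $k>0$ is real. Taking products of powers shows that $\rho_t$ is convex in $x$. Taking $f\in S_1$ with $w_t(f)=0$ shows that $\rho_t$ is finite and that $\rho_t(0)\le1$. By Step 2, $\rho_t(0)\ge\frac12$.

For fixed $x$, the function $t\mapsto\rho_t(x)$ on $[j,j+1]$ is an infimum of continuous concave functions. It is therefore concave and upper semicontinuous, and hence continuous. So the sets
\[
T_\pm=\{\,t:\rho_t(\pm x)\ge\rho_t(0)\text{ for all }x\in[0,1]\,\}
\]
are closed. They cover $[0,l+1]$ by convexity. Since $w_0^\kappa\ge\chi_1$, we have $\rho_0(x)\ge1+x$, and so $0\in T_+$. Likewise $l+1\in T_-$. Thus there is $t\in T_+\cap T_-$. Put
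\[
w_*=2w_t^\kappa/\rho_t(0).
\]
Because $\rho_t$ attains its minimum at $0$, we have $w_*\ge\chi_1+\chi_2$ on homogeneous elements of $B$. Each of $w_*,\chi_1,\chi_2$ is computed as a minimum over homogeneous components, so the inequality holds on all of $B$.

We claim that for every $\eta>0$ there are $0\ne f\in B_m$ and $k>0$ with
\begin{equation}\label{eq.Extremal}
\chi_1(f)\ge k,\qquad\chi_2(f)\ge k,\qquad w_*(f)<(2+\eta)k,\qquad\kappa m\ge k/4.
\end{equation}
If $t=0$ or $t=l+1$, take $k=\kappa$ and $f\in S_1$ with $w_t(f)=0$. Otherwise take $(f,k)$ almost computing $\rho_t(0)$, so that the first three conditions hold. By concavity and \eqref{eq.Dominate}, there are $i$ and $s\in(0,1]$, depending only on $t$, with
\[
w_t^\kappa(f)\ge(1-s)v_i^\kappa(f)+2s\,v_i(f)\ge(1-s)k+2s(k-\kappa m).
\]
Since $\rho_t(0)\le1$, we may assume that the left side is at most $(1+s/2)k$. Then $\kappa m\ge k/4$, proving the claim.

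Fix $0\ne h\in S_1$. Replacing $(f,k)$ by $(f^eh,ek)$ with $e\gg0$, we may also assume in \eqref{eq.Extremal} that $f\in hB$.

\smallskip\noindent\emph{Step 4: boundaries on the cone.}
Let $\delta>0$ be rational. Since $M+\delta L$ is ample, there are effective divisors $D_1,\dots,D_q\sim_{\bQ}M+\delta L$ with no common point. Put $\Delta_j=\Delta+D_j$, so that $a=\max_ja_{X,\Delta_j}$.

Let $\pi:\widetilde C=\Spec_X\bigoplus_{m\geq0}\cO_X(mL)\to X$, with zero section $X_0$. The natural map $\widetilde C\to C$ is projective and birational. We have $K_{\widetilde C}+X_0\sim\pi^*K_X$ and $X_0\sim-\pi^*L$. Hence
\[
K_{\widetilde C}+\pi^*\Delta_j+(1+\delta)X_0\sim_{\bQ}0,
\]
and this divisor is the crepant pullback of $K_C+\Theta_j$ for a pair $(C,\Theta_j)$.

For a valuation $w$ with a center on $C$, put $w_X=w|_F$ and $\mu(w)=w(X_0)$. Then $w(g)=w_X(g)+\mu(w)\deg g$ for homogeneous $g$, and $w(S_d)=d\mu(w)$ for all $d$. If $w$ is divisorial, then
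\begin{equation}\label{eq.Cone}
a_{C,\Theta_j}(w)\ge a_{X,\Delta_j}(w_X)-\delta\mu(w),
\end{equation}
where the log discrepancy of the trivial valuation is read as $0$. To see this, pass to a model of $X$ on which $w_X$ is given by a divisor $E$. Over the generic point of $E$, the divisor $\pi^*E+X_0$ has simple normal crossings, and so is log canonical. If $w_X$ is trivial, use $X_0$ alone.

Equality holds in \eqref{eq.Cone} for the monomial valuations $v^0$ and $v^\kappa$ with $v\in\cV_1\cup\cV_2$. So these have $a_{C,\Theta_j}\le-1$. The only negative components of $\Theta_j$ are cones over negative components of $\Delta$. It follows that $B$ and the pairs $(C,\Theta_j)$ are as in Section 6, and that $\chi_1$ and $\chi_2$ satisfy $(P_1)$. Note that $B$, $\chi_i$ and $w_*$ do not depend on $\delta$.

\smallskip\noindent\emph{Step 5: the contradiction.}
Since $N_1\cap N_2=\emptyset$, there is $d\geq1$ with
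\[
S_d=H^0(X,\mathcal I_{N_1}(dL))+H^0(X,\mathcal I_{N_2}(dL)).
\]
Let $\gamma$ be as in Proposition \ref{prop.Nklt}(b). Then $\chi_1+\chi_2\ge2\kappa d+\gamma$ on each of the two summands. Choose, in this order:
\begin{itemize}
\item $0<\eta<1/3$ with $4\eta<\gamma/(8\kappa d)$;
\item $f\in hB$ of degree $m$ and $k>0$ as in \eqref{eq.Extremal};
\item $\delta>0$ with $3k\delta\le\eta/2$.
\end{itemize}
Proposition \ref{prop.Sum} gives a valuation $u$ with
\[
u(S_d)\ge2\kappa d+\gamma,\qquad u(f)\le(2+2\eta)k,\qquad a_{C,\Theta_j}(u)\le-2\ \text{ for all }j.
\]
Theorem \ref{thm.Approx} then gives a divisorial valuation $w$, with a center on $C$, such that
\[
\mu(w)\ge2\kappa+\frac{\gamma}{2d},\qquad w(f)\le(2+3\eta)k,\qquad a_{C,\Theta_j}(w)\le-2+\frac\eta2\ \text{ for all }j.
\]
Since $u(h)\le u(f)<3k$, we may also require $w(h)\le3k$. As $h\in S_1$, this gives $\mu(w)\le3k$.

By \eqref{eq.Cone}, $a(w_X)\le-2+\eta<0$. So $w_X/|a(w_X)|$ belongs to $\cV_1$ or to $\cV_2$. Since $f\in B_m$ and $\chi_1(f),\chi_2(f)\ge k$, we get
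\[
w_X(f)\ge(2-\eta)\max\{0,k-\kappa m\}\ge2(k-\kappa m)-\eta k.
\]
Therefore
\[
w(f)=w_X(f)+m\mu(w)\ge(2-\eta)k+\frac{\gamma m}{2d}\ge\Big(2-\eta+\frac{\gamma}{8\kappa d}\Big)k>(2+3\eta)k.
\]
This contradiction proves (b).
\end{proof}

\section{Further open questions}

Theorem \ref{thm.Approx} shows that a valuation of negative log discrepancy is approximated by divisors of negative log discrepancy. It does not settle the borderline case.

\begin{question}
If $a_{X,\Delta}(v)=0$, is the center of $v$ contained in the center of a divisor of log discrepancy at most $0$?
\end{question}

In characteristic zero, with $\Delta\geq0$, the non-klt locus has at most two connected components near a fiber when $-(K_X+\Delta)$ is only nef \cite{Bir,FS}.

\begin{question}
Does this bound hold in the setting of Theorem \ref{thm.Main}?
\end{question}

Finally, the test ideals of \cite{HLS} exist over any complete Noetherian local ring of residue characteristic $p$, while our use of \cite{BMP2} and \cite{dJ} restricts the base.

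\begin{question}
Do Theorems A and B hold over every such ring?
\end{question}

\end{document}
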